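\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{theorem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
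\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Ocal}{\calO_{\mathcal{E}}}
\newcommand{\gotha}{\mathfrak{a}}
\newcommand{\gothm}{\mathfrak{m}}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Arithmetic families of supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct analogues of Hida families for $\GL_n$ whose classical members are supercuspidal at $p$. They are finite and flat over a connected region at the boundary of the character space of an unramified elliptic torus, and each irreducible component contains automorphic points of every regular weight and of unbounded conductor. For $\GL_2$ over $\QQ$ we obtain one-parameter families, without complex multiplication, containing infinitely many weight two newforms that are supercuspidal at $p$. We assume that $p>28n$ and that the residual representation is irreducible and generic at $p$.
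\end{abstract}

\tableofcontents

\section{Introduction}

The $p$-adic families of Hida \cite{hida} and of Coleman and Mazur \cite{CM}, and their analogues in higher rank, consist of automorphic forms of finite slope. Kedlaya, Pottharst and Xiao \cite{KPX} described the structure on the Galois side that holds such a family together: its $(\varphi,\Gamma)$-module has a triangulation over a dense open subset, and is trianguline at every point. The triangulation varies analytically although the Hodge--Tate weights are unbounded, and it is the basis for most arithmetic applications of these families.

Forms that are supercuspidal at $p$ lie outside this theory. Their Jacquet modules vanish, so no operator $U_p$ is available to cut out a space of finite rank, and their $(\varphi,\Gamma)$-modules over the Robba ring are irreducible. Automorphic induction of characters does give families of such forms, for instance CM families at an inert prime. The question is whether there is a general theory of supercuspidal families, or only such examples. We show that there is a theory parallel to Hida's, in every rank.

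Let $L$ be the unramified extension of $\Qp$ of degree $n\geq2$. Call a finite order character of $1+p\calO_L$ \emph{regular} if it is nontrivial and a power of it of order $p$ has $n$ distinct conjugates under $\Gal(L/\Qp)$. Our weight space $\calW$ is a connected open subspace of the $n$-dimensional space of characters of $1+p\calO_L$. It contains every character
\[
\chi=\chi_0\prod_{\sigma:L\to\overline\QQ_p}\sigma^{k_\sigma},\qquad \chi_0\text{ regular},\quad k_\sigma\in\ZZ .
\]
Such a $\chi$ is called \emph{classical} if the $k_\sigma$ decrease strictly for a certain ordering of the embeddings, which depends on the residual representation and on the conductor of $\chi_0$ (Definition~\ref{D:classical}). Thus every regular $\chi_0$, together with every set of $n$ distinct integers, gives one classical point. Here is the main result; see Hypotheses~\ref{H:generic} and~\ref{H:global} for the precise assumptions.

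\begin{theoremA}
Let $F$ be a CM field in which the prime $p>28n$ splits completely, and put $d=[F^+:\QQ]$. Let $\rhobar:G_F\to\GL_n(\overline\FF_p)$ be polarized, potentially diagonalizably automorphic, irreducible on $G_{F(\zeta_p)}$, and irreducible and generic at each place above $p$. Then there is a finite flat surjective morphism of rigid spaces $\calX\to\calW^d$, and a family of polarized lifts of $\rhobar$ over $\calX$, with the following property. Every point of $\calX$ above a classical weight $(\chi_v)_v$ comes from a cuspidal automorphic representation of $\GL_n(\mathbb A_F)$ that is supercuspidal at all places above $p$, with Hodge--Tate weights and wild inertial types given by the $\chi_v$.
\end{theoremA}

Every irreducible component of $\calX$ maps onto $\calW^d$, so it contains forms of all regular weights and of unbounded conductor. The family is constructed integrally, as a finite free algebra over a ring that also has points over local fields of characteristic $p$. For modular forms we obtain the following.

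\begin{theoremB}
Let $p\geq59$, and let $\rhobar:G_\QQ\to\GL_2(\overline\FF_p)$ be odd, irreducible on $G_{\QQ(\zeta_p)}$, and irreducible and generic at $p$. There is a family of lifts of $\rhobar$, finite flat and surjective over $\calW$, whose points of classical weight are Tate twists of the representations attached to newforms that are supercuspidal at $p$. Over a suitable annulus in $\calW$, every irreducible component contains, for each $m\geq2$, a newform of weight two whose level is exactly divisible by $p^{2m}$. If $\rhobar$ is not induced from a quadratic field, none of these forms has complex multiplication.
\end{theoremB}

Both theorems come from a local construction. A closed annulus $I$ whose two boundary circles are related by $\varphi$ is a fundamental domain for Frobenius, so a $(\varphi,\Gamma)$-module amounts to a $\Gamma$-equivariant bundle on $I$ together with a gluing of its two ends. We replace the triangulation by a $\Gamma$-stable flag \emph{on $I$ alone}, and we let the gluing move the flag by a cyclic permutation. Such a flag is enough to force the de Rham property at classical weights, because $I$ contains a zero of $t=\log(1+\pi)$. The gluing is possible because, for $\chi\in\calW$, there are no extensions between distinct graded pieces on either boundary circle, so that the flag splits canonically there. The construction is modelled on the description of irregular connections by Stokes matrices, and the twist by a permutation on the definition of Deligne--Lusztig varieties. As a by-product we find formally smooth components of potentially crystalline deformation rings of wild supercuspidal type, in every rank and every regular weight, all with the same special fiber (Theorem~\ref{T:fibers}).

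We do not construct a full supercuspidal eigenvariety. Just as Hida theory sees only ordinary forms, $\calX$ sees only the forms lying on one component of each local deformation ring. We also do not treat ramified tori or types of depth zero. The bound $p>28n$ comes from our estimates and is not meant to be sharp.

There is earlier work in several directions. Coleman and Stein \cite{CS} studied the approximation of single eigenforms of infinite slope. Emerton and Pa\v{s}k\=unas \cite{EP} proved that supercuspidal points of fixed weight are dense in local deformation rings and big Hecke algebras, which have larger dimension than weight space. Conti \cite[Theorem~9.1]{conti} states that a $p$-adic family of supercuspidal eigenforms must be a CM family. As we understand that statement, Theorem~B is incompatible with it. His approach passes through potentially trianguline representations, which play no role here; we have not located the source of the discrepancy, and we give all our estimates explicitly. Components of potentially crystalline deformation rings are studied in \cite{LLHLM} for generic tame types, and by An \cite{an} for wild principal series types in rank two.

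Our weight space is modelled on the boundary regions of \cite{AIP,LWX}. The dependence of the classical weights on the conductor modulo $n$ recalls the plus and minus local units in Rubin's conjecture \cite{BKO}, and analytic variation near ramified characters of a nonsplit torus appears in the $p$-adic $L$-functions of Andreatta and Iovita \cite{AI}. Our estimates for $\psi$ follow the method of \cite{CC} and \cite[\S3.1]{KPX}, the approximation argument in \S\ref{S:gluing} is of the kind used in \cite{kedlaya,KL}, and the global input is \cite{BLGGT}.

\subsubsection*{Structure of the paper}

In \S\ref{S:characters}, we bound the radius of overconvergence of the universal character of $1+p\calO_L$ and define $\calW$. In \S\ref{S:local}, we state the main local result (Theorem~\ref{T:main}) and deduce from it a family of Galois representations with potentially crystalline classical fibers. In \S\ref{S:proof}, we prove Theorem~\ref{T:main}. In \S\ref{S:global}, we prove Theorems~A and~B.

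\subsubsection*{Notation}

Throughout, $n\geq2$ and $p>28n$. We put
\[
s=2n,\qquad \eps=s/p<1/14,\qquad N=p^n-1 .
\]
The field $E$ is a sufficiently large finite extension of $\Qp$, with ring of integers $\calO$, uniformizer $\varpi$ and residue field $\FF$. The residue field of $L$ is $k_L$, and $\sigma_1,\dots,\sigma_n$ are the embeddings of $L$ into $E$. The Artin map sends uniformizers to geometric Frobenius elements, and the cyclotomic character has Hodge--Tate weight $1$. A character of $1+p\calO_L$ is extended trivially on $p$ and on the roots of unity of $L$, and is then viewed as a character of $G_L$. We write $\Ind$ for induction from $G_L$ to $G_{\Qp}$.

\section{Families of characters}\label{S:characters}

The general overconvergence theorems give a model of a $(\varphi,\Gamma)$-module only on annuli close to the unit circle. We need the model of a character on an annulus further inside, where the character dominates the action of $\Gamma$ on functions. This section provides it.

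\subsection{Functions on circles}

\begin{notation}
Let $\varphi$ and $\Zp^\times=\Delta\times\Gamma$ act on $\Zp[\![\pi]\!]$ as usual, where $\Delta=\mu_{p-1}$ and $\Gamma$ is generated by $\gamma=1+p$. Put $u=-p+\sum_{a\in\FF_p}(1+\pi)^{[a]}$. Then $u\in\pi^{p-1}\Zp[\![\pi]\!]^\times$ and $\Zp[\![\pi]\!]^\Delta=\Zp[\![u]\!]$. Moreover
\begin{equation}\label{E:u}
\varphi(u)\in u^p+pu\Zp[\![u]\!],\qquad
\gamma(u)=u\big(1+(u+p)b\big)\quad\text{with }b\in\Zp[\![u]\!]^\times .
\end{equation}
Indeed, $\gamma$ fixes the points $\pi=0$ and $\pi=\zeta_p-1$, at which $u=0$ and $u=-p$, and $pb(0)=(1+p)^{p-1}-1$. We always take $\Delta$-invariants of $(\varphi,\Gamma)$-modules, so that they are written in the variable $u$.
\end{notation}

\begin{defn}
A \emph{coefficient ring} is a $\Zp$-algebra $A$ that is complete for a function $v:A\to\ZZ\cup\{\infty\}$ satisfying the ultrametric inequality, $v(xy)\geq v(x)+v(y)$, $v(1)=0$ and $v(p)\geq s$. We let $\gamma$ act trivially on $A$, and $\varphi$ by an isometric automorphism. The latter is the Frobenius when $A$ is a quotient of $\calO_L$, and is trivial otherwise.

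For $0<r\leq s$, let $\calR_r$ be the ring of series $f=\sum_{j\in\frac1N\ZZ}f_ju^j$ over $A$ such that $v(f_j)+rj\to\infty$ as $|j|\to\infty$, and put $v_r(f)=\min_j(v(f_j)+rj)$. We call $f$ \emph{integral} if all $v(f_j)\geq0$. The binomial series extends $\varphi$ and $\gamma$ to $u^{1/N}$. By \eqref{E:u}, $\gamma$ is an isometry of $\calR_r$, and
\begin{equation}\label{E:basic}
v_r((\gamma-1)f)\geq v_r(f)+r,\qquad v_\eps(\varphi f)=v_s(f).
\end{equation}
We say that an operator \emph{loses at most $C$} if it lowers valuations by at most $C$.
\end{defn}

\subsection{The $\psi$ operator}

Put $\calR_r'=\calR_r\otimes_{\Zp[\![u]\!]}\Zp[\![\pi]\!]=\bigoplus_{i=0}^{p-2}\pi^i\calR_r$, with $v_r(\pi)=r/(p-1)$. Its $\Delta$-invariants are $\calR_r$. Since $\gamma(\pi)=\pi+(1+\pi)\varphi(\pi)$, the formulas \eqref{E:basic} also hold on $\calR'_r$.

\begin{lemma}\label{L:psi}
Every $f\in\calR'_\eps$ is uniquely of the form $\sum_{i=0}^{p-1}(1+\pi)^i\varphi(f_i)$ with $f_i\in\calR'_s$, and $v_s(f_i)\geq v_\eps(f)-\eps$ for all $i$.
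\end{lemma}
\begin{proof}
Up to terms whose valuation is larger by a fixed amount, $\pi^{p-1}$ is a constant unit times $u$, and $\varphi$ raises each monomial $\pi^iu^j$ to the $p$th power. The group of monomials modulo the relation $\pi^{p-1}=u$ has no $p$-torsion, and $1,\pi,\dots,\pi^{p-1}$ represent it modulo $p$th powers. By successive approximation, these elements form an orthogonal basis of $\calR'_\eps$ over $\varphi(\calR'_s)$. They have valuation at most $\eps$, and they span the same $\ZZ$-module as the $(1+\pi)^i$.
\end{proof}

Put $\psi(f)=f_0$. This operator is a left inverse of $\varphi$, commutes with $\Delta\times\Gamma$, and maps $\calR_\eps$ to $\calR_s$.

\begin{lemma}\label{L:inverse}
Let $d\in\calR_s$ satisfy $v_s(d-1)\geq1$.
\begin{itemize}
\item[(1)] The operator $\varphi(d)\gamma-1$ is bijective on $\calR_\eps^{\psi=0}$, and its inverse loses at most $3\eps$.
\item[(2)] Suppose that $d-1$ has an inverse of valuation at least $-1$. Then $d\gamma-1$ is bijective on $\calR_s$ and $\varphi(d)\gamma-1$ is bijective on $\calR_\eps$. Both inverses lose at most $1+\eps$.
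\end{itemize}
\end{lemma}
\begin{proof}
It suffices to work in $\calR'_r$ and then take $\Delta$-invariants. Since $\gamma(1+\pi)=(1+\pi)\varphi(1+\pi)$, the operator $\varphi(d)\gamma-1$ acts on the component $f_i$ of Lemma~\ref{L:psi} by
\[
(1+\pi)^id\gamma-1=\big((1+\pi)^i-1\big)+(1+\pi)^i(d\gamma-1).
\]
For $i\neq0$, the first term is multiplication by an element of $\pi\Zp[\![\pi]\!]^\times$, of valuation $s/(p-1)\leq2\eps$, and the second term raises $v_s$ by at least $1$. So the operator has an inverse losing at most $2\eps$, which gives (1). In (2) we also have $d\gamma-1=(d-1)+d(\gamma-1)$, where the second term raises $v_s$ by at least $s>1$. Hence $d\gamma-1$ has an inverse losing at most $1$, which takes care of $i=0$.
\end{proof}

\subsection{The universal character}

Let $\Ocal$ be the $p$-adic completion of $\calO_L(\!(u)\!)$. In this subsection we compute $v_r$ on $\Ocal$ using $v=s\cdot\ord_p$. Choose a basis $g_1,\dots,g_n$ of $1+p\calO_L$, so that $\Zp[\![1+p\calO_L]\!]=\Zp[\![T_1,\dots,T_n]\!]$ with $T_j=[g_j]-1$. The \'etale $(\varphi,\Gamma)$-module of the universal character of $1+p\calO_L$ is free of rank one over $\Ocal[\![T_1,\dots,T_n]\!]$.

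\begin{prop}\label{P:rank one}
This module has a basis on which $\varphi$ and $\gamma$ act by $a=1+\sum_{J\neq0}a_JT^J$ and $c=1+\sum_{J\neq0}c_JT^J$, with the following properties.
\begin{itemize}
\item[(1)] We have $v_s(c_J)\geq-4\eps(|J|-1)$ and $v_\eps(a_J)\geq-4\eps(|J|-1)-3\eps$.
\item[(2)] The coefficient of $T_j$ in $c$ lies in $\calO_L[\![u]\!]$. Let $\beta_j$ be its constant term.
\item[(3)] The map $\beta:\Hom(1+p\calO_L,\FF_p)\to k_L$, $\lambda\mapsto\sum_j\lambda(g_j)\beta_j$, is bijective. It takes Galois orbits to Galois orbits.
\end{itemize}
\end{prop}
\begin{proof}
We first check that $\psi-1$ is surjective on $\Ocal$, or equivalently on $k_L(\!(u)\!)$. By Lemma~\ref{L:psi}, $\psi$ preserves $k_L[\![u]\!]$ and strictly decreases the order of a pole, so every class in the cokernel is represented in $k_L[\![u]\!]$. For $f\in uk_L[\![u]\!]$ we have $f=(\psi-1)\sum_{i\geq1}\varphi^i(f)$. Finally $\psi(u)=1-p$, so a constant $x\in k_L$ equals $\psi(\varphi(x)u)$ and also has trivial class.

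Start from a basis that is congruent to $1$ modulo the $T_j$. Multiplying it by $1+gT^J$ adds $(1-\psi)g$ to $\psi(a_J)$, and changes no other coefficient of $a$ of degree at most $|J|$. So we may assume that $\psi(a_J)=0$ for all $J\neq0$. The relation $a\varphi(c)=c\gamma(a)$ reads
\begin{equation}\label{E:cocycle}
(\gamma-1)a_J=(\varphi-1)c_J+f_J,\qquad
f_J=\sum_{I\neq0,J}\big(a_I\varphi(c_{J-I})-\gamma(a_I)c_{J-I}\big).
\end{equation}
Applying $\psi$ gives $c_J=\psi(c_J)-\psi(f_J)$.

If $|J|=1$, then $c_J=\psi(c_J)$. Suppose that $c_J\in\calO_L[\![u]\!]+p^kc'$ with $c'\in\Ocal$. Then $\psi(c')-c'\in\calO_L[\![u]\!]$, so $c'$ has no pole modulo $p$. This proves (2) by induction on $k$.

We prove (1) by induction on $|J|$. It suffices to do so over each coefficient ring $\calO_L/p^k$, where no valuation is $-\infty$. An integral series $f$ satisfies $v_\eps(f)\geq v_s(f)/p$. For $|J|\geq2$, the inductive hypothesis therefore gives $v_\eps(f_J)\geq-4\eps(|J|-2)-3\eps$. By Lemma~\ref{L:psi},
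\[
v_s(c_J)\geq\min\{v_s(c_J)/p-\eps,\ -4\eps(|J|-1)\}.
\]
If the first term is the minimum, then $v_s(c_J)\geq-2\eps$. So the bound for $c_J$ holds in either case, and for $|J|=1$ it follows from (2). The right side of the first equation in \eqref{E:cocycle} now has $v_\eps\geq-4\eps(|J|-1)$, and Lemma~\ref{L:inverse}(1) with $d=1$ gives the bound for $a_J$.

For (3), let $(\bar a,\bar c)$ be the linear combination modulo $p$ of the pairs $(a_J,c_J)$, $|J|=1$, with coefficients $\lambda(g_j)$. It describes the self-extension of $\FF_p$ defined by $\lambda$, and $\beta(\lambda)=\bar c(0)$. Suppose that $\bar c(0)=0$. Then $(\gamma-1)\bar a\in uk_L[\![u]\!]$, so $\bar a$ has a pole of order at most $2$ by Lemma~\ref{L:inverse}(1). A pole of order $j\in\{1,2\}$ would give $(\gamma-1)\bar a$ a nonzero term in $u^{1-j}$, by \eqref{E:u}. Hence $\bar a\in k_L[\![u]\!]$. After subtracting the coboundary of an element of $uk_L[\![u]\!]$, we may assume that $\bar a$ is constant. Then $\bar c$ is fixed by $\varphi$ and divisible by $u$, so it vanishes. The extension is therefore unramified, and $\lambda=0$. Thus $\beta$ is injective, hence bijective.

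Finally, two cocycles with $\psi(\bar a)=0$ in the same class differ by the coboundary of an element fixed by $\psi$. Such an element lies in $k_L[\![u]\!]$, so $\bar c(0)$ depends only on the class. Conjugating $\lambda$ amounts to applying an element of $\Gal(L/\Qp)$ to the coefficients of $(\bar a,\bar c)$, which gives the last assertion.
\end{proof}

\subsection{Weight space}

Put $\ell_i=\sum_j\sigma_i(\beta_j)T_j$. The $\beta_j$ form a basis of $\calO_L$, so $\calO[\![1+p\calO_L]\!]=\calO[\![\ell_1,\dots,\ell_n]\!]$.

\begin{defn}
Let $\calW$ be the space of characters of $1+p\calO_L$ at which
\[
|\ell_i-\ell_j|=\max_k|\ell_k|\geq|p|^{1/(s+1)}\qquad\text{for all }i\neq j.
\]
Put $T=\ell_1-\ell_2$ and $y_i=\ell_i/T$, so that $y_1=1+y_2$. Let $C$ be the $p$-adic completion of $\calO[y_2,\dots,y_n,\prod_{i<j}(y_i-y_j)^{-1}]$. Then $\calW$ is the product of the annulus $|p|^{1/(s+1)}\leq|T|<1$ with the affinoid of $C[1/p]$, so it is smooth and geometrically connected.

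Let $\bA$ be the ring of series $\sum_{j\in\ZZ}f_jT^j$ over $C$ such that $j+(s+1)\ord_p(f_j)$ is nonnegative and tends to $\infty$ as $j\to-\infty$. Here $\ord_p(f)$ is the largest integer $k$ with $f\in p^kC$. This ring is $T$-adically complete. It is noetherian, being a quotient of the $T$-adic completion of $C[\![T]\!][x]$ by $x\mapsto p/T^{s+1}$. The $T$-adic order $v$ makes $\bA[1/T]$ a coefficient ring with $v(p)=s+1$, and $|f(\chi)|\leq|T(\chi)|^{v(f)}$ for $\chi\in\calW$.
\end{defn}

\begin{lemma}\label{L:points}
Let $\chi=\chi_0\prod_\sigma\sigma^{k_\sigma}$, where $\chi_0$ has finite order and $k_\sigma\in\ZZ$. Then $\chi\in\calW$ if and only if $\chi_0$ is regular. In that case $|T(\chi)|=|\zeta_{p^{m-1}}-1|$, where $p^m$ is the conductor of $\chi_0$.
\end{lemma}
\begin{proof}
We have $\ell_i(\chi)\equiv\ell_i(\chi_0)\pmod p$, so we may assume that $\chi=\chi_0\neq1$. Write $\chi_0=\zeta^\lambda$, where $\zeta$ has order $p^{m-1}$ and $\lambda:1+p\calO_L\to\Zp$ is surjective. Then $\ell_i(\chi_0)/(\zeta-1)$ reduces to $\sigma_i(\beta(\lambda\bmod p))$, and $|\zeta-1|^{s+1}\geq|p|$. Now apply Proposition~\ref{P:rank one}(3).
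\end{proof}

\begin{notation}\label{N:ac}
From now on, $a$ and $c$ denote the diagonal matrices with entries $a_i=\sigma_i(a)$ and $c_i=\sigma_i(c)$, viewed as series over $\bA$. Since now $v(p)>s$, Proposition~\ref{P:rank one} shows that $a_i\in\calR_\eps$ and $c_i\in\calR_\eps\cap\calR_s$. They are integral and congruent to $1$ modulo $T$, and
\begin{equation}\label{E:ac}
v_\eps(a_i-1)\geq1-3\eps,\qquad c_i\in\ell_i+Tu\bA[\![u]\!]+c_i'\quad\text{with }v_\eps(c'_i),\,v_s(c'_i)\geq2-4\eps .
\end{equation}
For $i\neq j$ we have $\ell_i-\ell_j\in T\bA^\times$. Hence $d=c_i/c_j$ satisfies the hypotheses of Lemma~\ref{L:inverse}(2).
\end{notation}

\section{The local family}\label{S:local}

In this section, we state the main local theorem and derive its consequences for Galois representations. The proof is postponed to the next section.

\subsection{The residual representation}

\begin{hypothesis}\label{H:generic}
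Let $\rhobar_p:G_{\Qp}\to\GL_n(\FF)$ be absolutely irreducible. Write $\rhobar_p=\Ind\bar\theta$, and let $\theta$ be the Teichm\"uller lift of $\bar\theta$. On inertia, $\bar\theta$ is a power of a fundamental character of level $n$, with exponent $\sum_{i=0}^{n-1}d_ip^i$ where $0\leq d_i<p$. We assume that $\rhobar_p$ is \emph{generic}, meaning that
\[
d_i-d_j\not\equiv0,\pm1,\pm2\pmod p\qquad\text{for }i\neq j .
\]
\end{hypothesis}

\begin{notation}\label{N:tame}
The character $\theta$ becomes unramified when $u^{1/N}$ is adjoined to the field of norms. Over the ring with $u^{1/N}$ adjoined, the $(\varphi,\Gamma)$-module of $\Ind\theta$ therefore has a basis $e=(e_1,\dots,e_n)$ such that $\gamma(e)=e$ and $\varphi(e)=eW$, with $W\in\GL_n(\calO)$ monomial. We index it so that $\calO_L$ acts on $e_i$ through $\sigma_i$. The module of $\Ind\theta$ itself is spanned by elements $u^{\nu_i}e_i$, where the $\nu_i\in\frac1N\ZZ$ run modulo $\ZZ$ through the numbers $-p^k\sum_jd_jp^j/N$.

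These are $n$ distinct points of the circle $\mathbb R/\ZZ$, so there is a gap of length at least $1/n$ between two consecutive ones. We fix representatives, and a numbering of the $\sigma_i$, such that
\[
\nu_{ij}=\nu_j-\nu_i\in(0,1-1/n]\qquad\text{for }i<j .
\]
The fractional parts of the $\nu_i$ lie in $\ZZ_{(p)}$, and are congruent modulo $p$ to the numbers $1+d_j$ in some order. Each $\nu_{ij}$ is a difference of two fractional parts, plus $0$ or $1$. So genericity implies that
\begin{equation}\label{E:units}
\nu_{ij}\text{ and }1+\nu_{ij}\text{ are $p$-adic units for }i<j.
\end{equation}
\end{notation}

\begin{notation}
Put $\bB=\bA[\![z_0,z_{ij}\,(i<j)]\!]$, and take $\bB[1/T]$ with its $T$-adic order as coefficient ring. Let $\calM_r$ be the ring of $n\times n$ matrices over $\calR_r$ whose $(i,j)$ entry has exponents in $\nu_i-\nu_j+\ZZ$. Let $v_r$ denote the minimum over the entries, and put $\calM_{[\eps,s]}=\calM_\eps\cap\calM_s$. The formula $\phi(X)=W\varphi(X)W^{-1}$ defines an isometry $\calM_s\to\calM_\eps$.

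A pair of matrices $(\Phi,G)$ defines operators on the span of the $u^{\nu_i}e_i$, by $\varphi(e)=e\Phi W$ and $\gamma(e)=eG$. They commute if and only if
\begin{equation}\label{E:commute}
\Phi\,\phi(G)=G\,\gamma(\Phi).
\end{equation}
The pair $(a,c)$ defines the module of $\Ind(\theta\chi)$ for the universal $\chi$. Finally, with $E_{ij}$ the matrix units, put
\[
Z=\sum_{i<j}z_{ij}u^{-\nu_{ij}}E_{ij},\qquad Q=(1+Z)^{-1}.
\]
The $(i,j)$ entry of $Q^{\pm1}$ is a constant times $u^{-\nu_{ij}}$, so $v_\eps(Q^{\pm1})\geq-\eps$.
\end{notation}

\subsection{Statement of the main result}

\begin{theorem}\label{T:main}
There exist $\Phi\in\calM_\eps^\times$ and $G,U\in\calM_{[\eps,s]}^\times$ with the following properties.
\begin{itemize}
\item[(1)] The matrices $\Phi$, $\Phi^{-1}$ and $G$ are integral, and \eqref{E:commute} holds.
\item[(2)] Modulo $T$, we have $\Phi=Q$, and all exponents in $G-1$ are at least $1/n$.
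\item[(3)] The matrix $UG\gamma(U)^{-1}$ is upper triangular with diagonal $c$.
\item[(4)] At $z=0$, the matrices $U^{\pm1}$ are integral and $\big(U\Phi\phi(U)^{-1},UG\gamma(U)^{-1}\big)=(a,c)$.
\end{itemize}
\end{theorem}

Part (3) is the flag on a fundamental annulus. Let $R_p$ be the universal deformation ring of $\rhobar_p$. Comparing determinants shows that $\rhobar_p\not\cong\rhobar_p(1)$, so $R_p$ is a power series ring over $\calO$ in $n^2+1$ variables.

\begin{cor}\label{C:galois}
There is a deformation $V$ of $\rhobar_p$ over $\bB$ whose $(\varphi,\Gamma)$-module is defined by the pair $((1+z_0)\Phi,G)$. It has the following properties.
\begin{itemize}
\item[(1)] At $z=0$, it is $\Ind(\theta\chi)$ for the universal $\chi$.
\item[(2)] Modulo $(\varpi,T)$, it is the base change of a deformation over $\FF[\![z]\!]$, and the resulting map $R_p\to\FF[\![z]\!]$ is surjective.
\item[(3)] The map $R_p\widehat\otimes_{\calO}\bA\to\bB$ is surjective, and its kernel is generated by $n(n+1)/2$ elements.
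\end{itemize}
\end{cor}
\begin{proof}
Modulo any power of $T$, the entries of $\Phi^{\pm1}$ and $G$ have finite polar parts. Modulo $T$, the matrix $G$ is a fixed point of $K\mapsto Q\phi(K)\gamma(Q)^{-1}$. If two matrices differ by terms of order at least $o\geq1/n$ in $u$, their images differ by terms of order at least $po-2\geq2o$. So $G$ is, modulo $T$, the limit of the iterates of the identity matrix. In particular, the pair $(\Phi,G)$ is defined over $\FF[\![z]\!]$ modulo $(\varpi,T)$, and it is $(1,1)$ modulo $\gotha=(\varpi,T,z)$. Also $\gamma-1$ raises orders in $u$ modulo $T$. It is thus topologically nilpotent, and the action of $\gamma$ extends to a continuous action of $\Gamma$.

For a $\bB$-module $M$ killed by a power of $\gotha$, form $\bigoplus_iu^{\nu_i}M(\!(u)\!)e_i$ with the given $\varphi$ and $\gamma$. Extend scalars to the maximal unramified extension of the $p$-adic completion of $\Zp(\!(u)\!)$, and let $V(M)$ be the kernel of $\varphi-1$ on the result. If $\gotha M=0$, the extended module is
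\[
\rhobar_p\otimes_{\FF}\big(M(\!(u)\!)\otimes_{\FF_p(\!(u)\!)}\FF_p(\!(u)\!)^{\mathrm{sep}}\big),
\]
and $\varphi-1$ is surjective with kernel $\rhobar_p\otimes M$. For finite-dimensional $M$ this is Artin--Schreier theory. The general case follows because, over a finite extension of $\FF_p(\!(u)\!)$, the terms of nonpositive order of a series involve a finite-dimensional subspace of $M$, and $\varphi-1$ is bijective on series of positive order. By d\'evissage the functor $V$ is exact, and lifts of a basis of $\rhobar_p$ form a basis of $V(\bB/\gotha^k)$. The limit over $k$ is the required deformation. Theorem~\ref{T:main}(4) gives (1), and the first paragraph gives the first half of (2).

For the second half, we must show that the tangent vectors of $\FF[\![z]\!]$ give nontrivial first order deformations. If the vector with coordinates $z_0,z_{ij}\in\FF$ gives the trivial one, then $\phi(X)-X=z_0-Z$ for some matrix $X$ over $\FF(\!(u^{1/N})\!)$. If $X$ had order $o<0$, the left side would have order $po$, so $po=-\nu_{ij}$ for some $i<j$. This contradicts \eqref{E:units}. Hence $X$ has no pole, and $Z=0$. Taking the trace of the constant terms gives $nz_0=0$.

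By (2), we may choose coordinates $x_k$ on $R_p$ such that the first $1+n(n-1)/2$ of them map to the variables $z$ modulo $(\varpi,T)$. Then $\bB$ is the power series ring over $\bA$ in their images. The kernel in (3) is generated by one relation for each remaining $x_k$, and there are $n(n+1)/2$ of these.
\end{proof}

\subsection{Classical fibers}

\begin{defn}\label{D:classical}
Let $\chi=\chi_0\prod_\sigma\sigma^{k_\sigma}$, where $\chi_0$ is regular of conductor $p^m$ and $k_\sigma\in\ZZ$. Put $k_i=k_{\sigma_i\circ\varphi^m}$. We call $\chi$ \emph{classical} if $k_1>k_2>\dots>k_n$.
\end{defn}

\begin{theorem}\label{T:fibers}
Let $\chi$ be classical, with values in the ring of integers $\calO'$ of a finite extension of $E$. Every $\overline\QQ_p$-point of the fiber $\calO'[\![z]\!]$ of $\bB$ at $\chi$ is potentially crystalline with Hodge--Tate weights $k_1,\dots,k_n$. Its inertial type is that of $\Ind(\theta\chi)$, and its Weil--Deligne representation is irreducible of conductor $p^{nm}$. The fiber is an irreducible component of the potentially crystalline deformation ring of this type and these weights, and all its points are potentially diagonalizable.
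\end{theorem}
\begin{proof}
Let $x$ be a point of the fiber, and put $\tau=|T(\chi)|$. Elements of $\calR_r$ specialize at $x$ to functions on the circle $|u|=\tau^r$. By integrality, $\Phi^{\pm1}$ converges on $\tau^\eps\leq|u|<1$ and $G$ converges on $\tau^s\leq|u|<1$. So these matrices define an overconvergent \'etale $(\varphi,\Gamma)$-module $D$, which is that of $V_x$ by \cite{CC}.

At $\pi=\zeta_{p^m}-1$ we have $|u|=\tau^{(p-1)/p}$, by Lemma~\ref{L:points}. This point lies in the annulus $\tau^s\leq|u|\leq\tau^\eps$. By Theorem~\ref{T:main}(3), the completion of $D$ at this point has a $\gamma$-stable flag of direct summands, whose graded pieces do not depend on $z$. Since $\Phi$ is invertible on $|u|\geq\tau^\eps$, the map $\varphi^k$ carries this flag to the completion at $\zeta_{p^{m+k}}-1$. For large $k$, the latter is Fontaine's module $\bD^+_{\mathrm{dif}}(V_x)$ over $K[\![t]\!]$, where $K=\Qp(\zeta_{p^{m+k}})$ \cite[\S5]{berger}.

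We compute the graded pieces at $z=0$, where the representation is $\Ind(\theta\chi)$. The localization map at level $m$ acts on $\calO_L$ by $\varphi^{-m}$. So the $i$th piece is the summand of $\bD^+_{\mathrm{dif}}(\theta\chi)$ belonging to the embedding $\sigma_i\circ\varphi^m$. As $\theta\chi$ is de Rham, this summand is isomorphic to $t^{k_i}K[\![t]\!]$, tensored with the coefficient field, compatibly with the operator $\nabla$ given by the Lie algebra of $\Gamma$. Now $\nabla=t\,d/dt$ is bijective on $t^{k_i-k_j}K[\![t]\!]$ for $i<j$. Hence the flag splits compatibly with $\nabla$, and $\bD^+_{\mathrm{dif}}(V_x)[1/t]$ has a horizontal basis. By Fontaine's criterion \cite{fontaine}, $V_x$ is de Rham with Hodge--Tate weights $k_i$.

The fiber is thus a family of de Rham representations with constant weights over an open polydisc. Its inertial type is constant, by \cite[Th\'eor\`eme~C]{BC} applied on closed polydiscs. At $z=0$, the type is a sum of $n$ characters, which restrict on wild inertia to the conjugates of $\chi_0$. They are distinct and permuted transitively by Frobenius. So every Weil--Deligne representation of this type is irreducible, has zero monodromy operator, and has conductor $p^{nm}$.

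By Corollary~\ref{C:galois}(3), the domain $\calO'[\![z]\!]$ is a quotient of $R_p\otimes\calO'$, and hence of the potentially crystalline deformation ring. Both have relative dimension $1+n(n-1)/2$ \cite[Theorem~3.3.8]{kisin}, so the fiber is an irreducible component. It contains $\Ind(\theta\chi)$, which becomes a sum of crystalline characters over a finite extension. Therefore all its points are potentially diagonalizable \cite[\S1.4]{BLGGT}.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

We now prove Theorem~\ref{T:main}. We write down a triangular action of $\gamma$ on the annulus, split it on the two boundary circles, and glue the splittings by means of $a$. The action is chosen so that the resulting Frobenius matrix is close to $Q$. This allows us to make everything integral by a change of basis. Every step commutes with setting $z=0$.

\subsection{Splitting on a circle}

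\begin{lemma}\label{L:split}
Let $r\in\{\eps,s\}$, and let $\Xi\in\calM_r$ be strictly upper triangular with $v_r(\Xi)>1+\eps$. There is a unique upper triangular unipotent $X\in\calM_r$ with $X^{-1}c\gamma(X)=c+\Xi$, and it satisfies $v_r(X-1)\geq v_r(\Xi)-1-\eps$.
\end{lemma}
\begin{proof}
The operator $\mathcal P(K)=c\gamma(K)c^{-1}-K$ acts on the $(i,j)$ entry by $(c_i/c_j)\gamma-1$, which preserves exponents modulo $\ZZ$. We claim that for $i\neq j$ it has an inverse losing at most $1+\eps$. For $r=s$ this is Lemma~\ref{L:inverse}(2). For $r=\eps$, use $c=a\phi(c)\gamma(a)^{-1}$. Conjugation by the isometry $a_i/a_j$ turns our operator into $\varphi(c_{i'}/c_{j'})\gamma-1$ for some $i'\neq j'$, and the same lemma applies. The equation to be solved is
\[
X-1=\mathcal P^{-1}(X\,\Xi\,c^{-1}),
\]
and the right side is a contraction on strictly upper triangular matrices $X-1$.
\end{proof}

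\subsection{A triangular action on the annulus}

\begin{notation}
Let $\calU$ be the ring of upper triangular matrices whose $(i,j)$ entry lies in $u^{\nu_i-\nu_j}\bB[\![u]\!]$, and let $\calN$ be its ideal of strictly upper triangular matrices. By \eqref{E:u}, we have $(\gamma-1)(u^k\calN)\subseteq(u+p)u^k\calN$ for all $k\in\ZZ$. On $\calM_\eps$ define
\[
w(X)=\min_{i,j}\big(v_\eps(X_{ij})+(\nu_j-\nu_i)\eps\big).
\]
This function is $\gamma$-invariant, satisfies $w(XY)\geq w(X)+w(Y)$, is nonnegative on $\calU$, and differs from $v_\eps$ by at most $\eps$.
\end{notation}

\begin{lemma}\label{L:outer}
There exist $P\in u\calN$ and $X_+\in\calM_\eps^\times$ such that
\[
X_+^{-1}c\gamma(X_+)=c+P\qquad\text{and}\qquad v_\eps(X_+Q-1)\geq1-6\eps .
\]
At $z=0$, we have $P=0$ and $X_+=1$.
\end{lemma}
\begin{proof}
Write $\equiv$ for congruence modulo matrices with $w\geq2-4\eps$. Elements of $p\,\calU$ and of $T^2u^{-2}\calU$ are congruent to zero. By \eqref{E:ac}, $c-1$ is congruent to a diagonal element of $T\calU$. Hence there are $P_0,P_1\in\calN$, vanishing at $z=0$, with
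\[
(1+Z)^{-1}c\gamma(1+Z)\equiv c+uP_0+TP_1 .
\]
We must remove the polar terms of $TP_1$. For $Y\in\calN$, put $X_1=(1+Z)(1+Tu^{-1}Y)$, and write $(\gamma-1)(u^{-1}Y)=(u+p)u^{-1}D(Y)$ with $D(Y)\in\calN$. Expanding to first order in $T$ gives
\[
X_1^{-1}c\gamma(X_1)\equiv c+uP_0+T\big(P_1+\Theta(Y)\big),\qquad
\Theta(Y)=D(Y)-YP_0+P_0\,u\gamma(u^{-1}Y).
\]
The map $\Theta$ induces an endomorphism of the finite free $\bB$-module $\calN/u\calN$. Modulo $p$, this endomorphism is
\[
Y\mapsto\big(-b(0)(1+\nu_{ij})Y_{ij}\big)_{ij}+[P_0,Y].
\]
The first summand is invertible by \eqref{E:units}, and the bracket increases the distance $j-i$ from the diagonal. So the endomorphism is invertible. Let $Y$ be the unique matrix in $\calN$ with entries in $\bB u^{-\nu_{ij}}$ such that $P_1+\Theta(Y)\in u\calN$, and put $P=uP_0+T(P_1+\Theta(Y))$.

We now have $X_1(c+P)\gamma(X_1)^{-1}=c+\Xi$, where $\Xi$ is strictly upper triangular and $w(\Xi)\geq2-4\eps$. Thus $v_\eps(\Xi)\geq2-5\eps$. Lemma~\ref{L:split} gives $X_2$ with $X_2^{-1}c\gamma(X_2)=c+\Xi$ and $v_\eps(X_2-1)\geq1-6\eps$. Since $w(X_1Q-1)\geq1-\eps$, the matrix $X_+=X_2X_1$ has the required properties.
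\end{proof}

\subsection{Gluing and integrality}\label{S:gluing}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $G_0=c+P$. All exponents in $P$ are at least $1/n$. So $G_0\in\calM_{[\eps,s]}^\times$, with $v_\eps(G_0)\geq0$ and $v_s(P)\geq s/n=2$. By Lemma~\ref{L:split}, there is $X_-\in\calM_s$ with $X_-^{-1}c\gamma(X_-)=G_0$ and $v_s(X_--1)\geq1-\eps$. Define
\[
\Phi_0=X_+^{-1}\,a\,\phi(X_-)\in\calM_\eps .
\]
The pair $(\Phi_0,G_0)$ satisfies \eqref{E:commute}, because
\[
\Phi_0\phi(G_0)=X_+^{-1}a\phi(c)\,\gamma\phi(X_-)=X_+^{-1}c\,\gamma\big(a\phi(X_-)\big)=G_0\gamma(\Phi_0).
\]
By Lemma~\ref{L:outer} and \eqref{E:ac}, we have $v_\eps(\Phi_0-Q)\geq1-7\eps>1/2$. At $z=0$ the pair is $(a,c)$.

Put $\kappa=1/(2\eps)>7$. Write $K=K^{\leq}+K^{>}$ for the decomposition of $K\in\calM_\eps$ into the terms with exponent at most $\kappa$ and the rest. We use two observations.
\begin{itemize}
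\item[(i)] If $v_\eps(K)>-1/2$, then $K^\leq$ is integral. If $v_\eps(K)>1/2$, its coefficients lie in $T\bB$. Both hold because $v$ takes integer values.
\item[(ii)] If all exponents of $K$ exceed $\kappa-1$, then $K\in\calM_{[\eps,s]}$ and
\[
v_\eps(\phi K)=v_s(K)\geq v_\eps(K)+(\kappa-1)(s-\eps)\geq v_\eps(K)+1.
\]
\end{itemize}

\emph{Making Frobenius integral.} We look for $H\in\calM_\eps$ such that
\[
\Phi=Q+H^\leq\qquad\text{and}\qquad U=1+H^>Q^{-1}
\]
satisfy $U\Phi=\Phi_0\phi(U)$. This condition is equivalent to
\[
H=(\Phi_0-Q)+\Phi_0\,\phi(H^>Q^{-1})-H^>Q^{-1}H^\leq .
\]
On the ball $v_\eps(H)\geq1-7\eps$, the linear term raises valuations by at least $1-2\eps$, by (ii). The quadratic term raises valuations of differences by at least $1-8\eps$. So the right side is a contraction of this ball, and has a fixed point $H$. By (i), $\Phi$ is integral and congruent to $Q$ modulo $T$. The geometric series for $(1+Q^{-1}H^\leq)^{-1}$ shows that $\Phi^{-1}$ is integral and that $v_\eps(\Phi^{\pm1})\geq-\eps$. Moreover $v_s(U-1)\geq v_\eps(U-1)\geq1-8\eps$, so $U\in\calM_{[\eps,s]}^\times$.

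Put $G=U^{-1}G_0\gamma(U)$. Then $(\Phi,G)$ satisfies \eqref{E:commute}, and (3) holds by construction. At $z=0$, the matrix $\Phi_0=a$ is integral, so the contraction preserves integral matrices. Then $H$ and $U^{\pm1}$ are integral, which gives (4).

\emph{Integrality of $G$.} Since $v_\eps(G)\geq0$, the matrix $G^\leq$ is integral by (i). By \eqref{E:commute},
\[
G^>=\big(\Phi\phi(G^\leq)\gamma(\Phi)^{-1}\big)^>+\big(\Phi\phi(G^>)\gamma(\Phi)^{-1}\big)^> .
\]
The first term on the right is integral. The second is obtained from $G^>$ by a linear operator that preserves integrality and, by (ii), raises $v_\eps$ by at least $1-2\eps$. Iterating expresses $G^>$ as a convergent sum of integral matrices. This completes the proof of (1).

Finally, $v_\eps(G-G_0)\geq1-8\eps>\eps$, so the terms of $G-G_0$ with exponent at most $1$ have coefficients in $T\bB$. As $G_0$ is congruent to $1+P$ modulo $T$, this gives (2).
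\end{proof}

\section{Automorphic families}\label{S:global}

We impose the local family as a condition on a global deformation ring. Its reduction does not depend on the weight, so finiteness over the whole weight space follows from finiteness at one classical point.

\subsection{Polarized representations}

We use the terminology of \cite[\S\S1.4, 2.1]{BLGGT}.

\begin{hypothesis}\label{H:global}
Let $F$ be an imaginary CM field in which $p$ splits completely, and put $d=[F^+:\QQ]$. Let $S$ be a finite set of finite places of $F^+$ that split in $F$, containing those above $p$, and choose a place $\tilde v$ of $F$ above each $v\in S$. Let $\mu:G_{F^+}\to\calO^\times$ be a totally odd algebraic character, and let $\rhobar:G_F\to\GL_n(\FF)$. We assume the following.
\begin{itemize}
\item[(a)] The representations $\rhobar$ and $\mu|_{G_F}$ are unramified outside $S$.
\item[(b)] The pair $(\rhobar,\bar\mu)$ is polarized and potentially diagonalizably automorphic. This holds, for instance, if it comes from a regular algebraic polarized cuspidal representation of level prime to $p$ with weights in the Fontaine--Laffaille range.
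\item[(c)] The restriction of $\rhobar$ to $G_{F(\zeta_p)}$ is absolutely irreducible.
\item[(d)] For $v\mid p$, the restriction of $\rhobar$ to $G_{F_{\tilde v}}$ satisfies Hypothesis~\ref{H:generic}.
\end{itemize}
\end{hypothesis}

Let $R$ be the universal ring for deformations of $\rhobar$ that are polarized with multiplier $\mu$ and unramified outside $S$. Obstruction theory and the global Euler characteristic formula \cite[\S\S2.2--2.3]{CHT} give a presentation
\begin{equation}\label{E:presentation}
R=\calO[\![x_1,\dots,x_g]\!]/(f_1,\dots,f_h),\qquad g-h=d\,n(n+1)/2 .
\end{equation}

\begin{theorem}[Barnet-Lamb, Gee, Geraghty, Taylor]\label{T:BLGGT}
For each $v\mid p$, fix a potentially diagonalizable component of a potentially crystalline deformation ring at $\tilde v$ with distinct Hodge--Tate weights. The quotient of $R$ defined by these components is finite over $\calO$, and each of its $\overline\QQ_p$-points comes from a regular algebraic polarized cuspidal automorphic representation.
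\end{theorem}
\begin{proof}
Note that $\zeta_p\notin F$ and $p\geq2(n+1)$. The second assertion is \cite[Theorem~4.2.1]{BLGGT}. The lifting rings at places not dividing $p$ are flat over $\calO$ \cite[Theorem~2.5]{shotton}. So it suffices to prove finiteness after also fixing a component of the generic fiber at each such place of $S$. There is an automorphic lift on the chosen components by \cite[Theorem~4.4.1]{BLGGT}, and finiteness then follows from \cite[Theorem~2.3.2]{BLGGT}.
\end{proof}

\begin{defn}
For $v\mid p$, let $R_v$, $\bA_v$ and $\bB_v$ be the rings of \S\ref{S:local} for $\rhobar|_{G_{F_{\tilde v}}}$, and let $I_v$ be the kernel of $R_v\widehat\otimes\bA_v\to\bB_v$. Let $\bA_F$ be the tensor product of the $\bA_v$ over $\calO$, completed at the ideal $\gothm$ generated by $\varpi$ and the elements $T$ of the factors. This ring is noetherian. Put
\[
\bT=(R\widehat\otimes_{\calO}\bA_F)/(I_v:v\mid p).
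\]
\end{defn}

\begin{theorem}\label{T:global}
The ring $\bT$ is a finite free $\bA_F$-module of positive rank. Let $(\chi_v)\in\calW^d$ be classical. The $\overline\QQ_p$-points of $\bT$ above $(\chi_v)$ are exactly the points of $R$ that lie, for each $v\mid p$, on the potentially crystalline component containing $\Ind(\theta_v\chi_v)$. Each of them comes from a regular algebraic polarized cuspidal automorphic representation that is supercuspidal at every place above $p$.
\end{theorem}
\begin{proof}
The description of the classical fibers is Theorem~\ref{T:fibers}. By Theorem~\ref{T:BLGGT}, these fibers are finite over $\calO$ and their points are automorphic. The local components above $p$ are supercuspidal by local-global compatibility \cite{BLGGT2}, since the Weil--Deligne representations are irreducible.

Let $\bar R$ be the quotient of $R/\varpi$ by the kernels of the maps $R_v\to\FF[\![z]\!]$ of Corollary~\ref{C:galois}(2). It is a nonzero local ring, and that corollary gives
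\[
\bT/\gothm\bT=\bar R\,\widehat\otimes_{\FF}\,\bA_F/\gothm .
\]
In particular, up to extension of $\FF$, the ring $\bar R$ is the special fiber of any classical fiber. So $\bar R$ is finite, and $\bT/\gothm\bT$ is free of finite rank over $\bA_F/\gothm$. By completeness, $\bT$ is finite over $\bA_F$.

By \eqref{E:presentation} and Corollary~\ref{C:galois}(3), $\bT$ is the quotient of $\bA_F[\![x_1,\dots,x_g]\!]$ by $g$ elements. Over each maximal ideal of $\bA_F$, they define a finite quotient of a regular local ring of dimension $g$, so they form a regular sequence there. The local criterion for flatness \cite[Corollary to Theorem~22.5]{matsumura} shows that $\bT$ is flat over $\bA_F$. It is therefore projective, and it is free because $\bT/\gothm\bT$ is.
\end{proof}

Theorem~A follows by taking for $\calX$ the finite flat cover of $\calW^d$ defined by $\bT$.

\subsection{Modular forms}

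\begin{proof}[Proof of Theorem~B]
Let $S$ be a finite set of primes containing $p$ and the primes at which $\rhobar$ ramifies, and let $R$ be the universal ring for deformations unramified outside $S$. As $\rhobar$ is odd, $R$ has a presentation \eqref{E:presentation} with $g-h=3$. The proof of Theorem~\ref{T:global} therefore applies, once we know the analogue of Theorem~\ref{T:BLGGT} for a classical fiber.

On such a fiber the determinant is prescribed on inertia at $p$. By class field theory, it then ranges over a finite flat $\calO$-scheme, so it suffices to treat the locus where it is a fixed character $\mu$. Choose an imaginary quadratic field $F$ in which $S$ splits, linearly disjoint from the field cut out by $\rhobar$ and $\zeta_p$. By \cite{KW} and genericity, a twist of $\rhobar$ comes from a newform of level prime to $p$ and weight at most $p-2$. Hence $(\rhobar|_{G_F},\mu)$ satisfies Hypothesis~\ref{H:global}. Restriction to $G_F$ is injective on tangent spaces because $p$ is odd. So our locus is a closed subscheme of the finite $\calO$-scheme of Theorem~\ref{T:BLGGT}. Its points are automorphic over $F$, and hence over $\QQ$ by cyclic descent \cite[Lemma~2.2.2]{BLGGT}. This proves the first assertion.

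Now consider the characters with $\chi(x)=x$ for $x\in1+p\Zp$. They are the characters $\sigma_1\cdot(1+\tau)^\lambda$ with $|\tau|<1$, where $\lambda:(1+p\calO_L)/(1+p\Zp)\to\Zp$ is an isomorphism. Conjugation negates $\lambda$, so $\beta(\lambda\bmod p)$ has two distinct conjugates. It follows, as in Lemma~\ref{L:points}, that this disc meets $\calW$ in the annulus $|p|^{1/5}\leq|\tau|<1$. For each $m\geq2$, choose $\chi_0$ of conductor $p^m$ and trivial on $1+p\Zp$. It is regular, and one of the two points $\chi_0\sigma_1$, $\chi_0\sigma_2$ of the annulus is classical, with Hodge--Tate weights $0$ and $1$. By Theorem~\ref{T:fibers}, the points above it come from newforms of weight two whose level is exactly divisible by $p^{2m}$. Every irreducible component of a finite flat cover of the annulus meets this fiber.

Finally, the residual representation of a CM form is induced from a quadratic field.
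\end{proof}

\begin{example}
The weight $12$ cusp form of level one is nonordinary at $p=2411$. Its residual representation has image containing $\mathrm{SL}_2(\FF_p)$, and is irreducible at $p$ with digits $11$ and $0$. Theorem~B, with $S=\{p\}$, gives an irreducible rigid analytic curve that carries a Galois representation and contains non-CM newforms of weight two and level $p^{2m}$ for every $m\geq2$. They are all supercuspidal at $p$ and congruent to the form we started with.
\end{example}

\end{document}
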